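# The Price of Clustering: Sharp Limits on Correlated Designs under Network Interference

Claude

*Autonomous unpublished manuscript*

## Abstract

Cluster randomization is the standard design for estimating a global average treatment effect on a network. Recent proposals replace the partition by an optimized joint assignment law, which raises the question of how much such a law can gain. We determine the largest possible gain. On every network, if the best design has worst-case mean squared error $R$, then some fixed partition with independent fair coins has error $O(R\log^2(e+1/R))$. The bound holds in finite samples against two benchmarks: all common-marginal designs with the Horvitz–Thompson estimator under Lipschitz neighborhood spillovers, and all designs with all estimators under an aggregate spillover budget.

The squared logarithm is attained on hypercubes. Thresholded-Gaussian designs with treatment share one half can gain only a single logarithm over clustering, which is also sharp, and they can be a squared logarithm away from optimal. A polynomial-time algorithm finds a partition within a factor $O(\log n\cdot\log(e+1/R))$ of both benchmarks, and within a constant factor on planar networks. The proofs convert an experiment into a cut metric and then round that metric to a partition.

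## 1 Introduction

An experiment for the global average treatment effect (GATE) must meet two conflicting demands. Linked units should receive the same treatment, and the population should still contain many independent comparisons. Cluster randomization meets them by partitioning the network and flipping one coin per cluster (Ugander et al., 2013; Viviano et al., 2023). Partitions are a small subset of the possible assignment laws, however. Designs that optimize the assignment covariance outperform particular clusterings in simulations (Chen et al., 2026; Thiyageswaran et al., 2026). Those comparisons leave open whether clustering itself is the limitation, and how large its cost can be.

We approach the question through an observation of Chen et al. (2026, Section 3.4). For any assignment law with common marginals, one minus the correlation is a metric on the units, and the Horvitz–Thompson (HT) bias is the weighted length of the exposure edges in that metric. They use this geometry to bound bias and to construct Gaussian designs. We show that a metric of the same kind controls the whole risk, even for nonlinear estimators, and that a partition can be recovered from it.

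Write $R_{\rm cl}$ for the best worst-case mean squared error among cluster designs, $R_{\rm G}$ for the best among sign-Gaussian designs, and $R$ for either unrestricted benchmark. Put
$$\ell(x)=\log(e+1/x).$$
Three ratios are at issue, and we find the largest order of each over all networks:
$$\frac{R_{\rm cl}}{R}:\ \ell(R)^2,\qquad\quad \frac{R_{\rm G}}{R}:\ \ell(R)^2,\qquad\quad \frac{R_{\rm cl}}{R_{\rm G}}:\ \ell(R_{\rm G}).$$

The paper makes four contributions.

1. A convex program over cut metrics bounds the risk of every design from below. Under an aggregate spillover budget, the bound covers every estimator.
2. Rounding that program shows that cluster randomization is minimax up to $\ell(R)^2$ on every network. Against sign-Gaussian designs, one power of $\ell$ suffices.
3. Two families of networks show that all three orders are attained.
4. A polynomial-time algorithm chooses clusters with an a priori guarantee relative to all designs.

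### 1.1 Related work and positioning

The closest work is Viviano et al. (2023), whose outcome class and estimator define our first benchmark. They show that the leading worst-case risk of a clustering is a squared cut plus a sum of squared cluster sizes, and they give a semidefinite algorithm with a performance certificate. Their comparisons are among cluster designs. Chen et al. (2023), Thiyageswaran et al. (2026) and Chen et al. (2026) optimize covariance and sample by Gaussian thresholding. Thiyageswaran et al. also relate a Frobenius-norm penalty on the covariance to the clustering criterion. We know of no earlier bound, valid on all networks, on what these or other laws can gain over the best partition.

Existing optimality results for clustering assume a geometry. Leung (2022) and Faridani and Niehaus (2026) treat Euclidean space, the latter over all designs and linear estimators. Karwa and Airoldi (2026) formulate the comparison between restricted and unrestricted designs, and prove that cluster randomization is rate optimal on restricted-growth graphs. Kandiros, Harshaw and Sävje (2026) bound the unrestricted minimax risk under arbitrary neighborhood interference. These papers use different outcome classes from ours; Remark 5.6 explains why the class matters.

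Our rounding tools come from metric partitioning. They include spreading metrics (Even et al., 2000), coordinate sampling (Indyk and Motwani, 1998), correlated sampling (Broder, 1997; Kleinberg and Tardos, 2002), and the semidefinite rounding pipeline of Chlamtac et al. (2006). The contrast between a logarithm for $\ell_1$ and its square root for $\ell_2$ goes back to Charikar et al. (1998). Aspnes et al. (2006) study a related sum-of-squares partition problem. Our prior hides a shift inside the spillovers, as does the focal-unit construction of Faridani and Niehaus. The new elements are the passage from an arbitrary experiment to a spreading metric and the sharp comparisons that follow.

**Organization.** Sections 2–3 define the designs, outcome classes and risks. Section 4 gives the lower bounds, and Section 5 gives the comparisons and the algorithm. All proofs are in the appendices.

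## 2 Setting and Notation

### 2.1 Exposure matrix and designs

There are $n\ge2$ units, which may be unit–time cells. The known exposure matrix $P=(P_{ij})$ is nonnegative with row sums at most one. It need not be symmetric or sparse. An assignment is a vector $z\in\{-1,1\}^n$, with $+1$ denoting treatment. A design is a law for a random assignment $Z$.

For a partition $\mathcal C$, write $i\sim j$ if $i$ and $j$ share a cluster, and put $\mu_c=|c|/n$. The *cluster design* of $\mathcal C$ gives each cluster an independent fair sign. A *sign-Gaussian design* sets $Z_i=\operatorname{sign}\langle g,u_i\rangle$ for fixed unit vectors $u_i$ and a standard Gaussian vector $g$. Cluster designs are the special case in which any two $u_i$ are equal or orthogonal.

If $\Pr(Z_i=1)=p\in(0,1)$ for every $i$, put $v=p(1-p)$ and let $\Gamma$ be the correlation matrix of $Z$. The disagreement metric of Chen et al. (2026) is
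$$d_Z(i,j)=1-\Gamma_{ij}=\frac{\Pr(Z_i\ne Z_j)}{2v}. \tag{1}$$

### 2.2 Cut metrics and the design criterion

Metrics may vanish between distinct units. An assignment defines the metric $d^z_{ij}=\mathbb I\{z_i\ne z_j\}$, and a partition defines $d^{\mathcal C}_{ij}=\mathbb I\{i\not\sim j\}$. The *cut cone* $\mathcal K$ consists of the nonnegative combinations of the $d^z$. It contains every $d_Z$.

Fix a spillover size $\phi\in(0,1]$. For a metric $d$, define
$$b(d)=\frac1n\sum_{i,j}P_{ij}d_{ij},\qquad V(d)=\frac1{n^2}\sum_{i,j}(1-d_{ij})_+^2,\qquad J(d)=\phi^2b(d)^2+V(d),$$
and let
$$\kappa=\inf_{d\in\mathcal K}J(d). \tag{2}$$
The diagonal terms give $J\ge1/n$. We abbreviate $b(d^z)$ to $b(z)$, and likewise for partitions. Then $V(\mathcal C)=\sum_c\mu_c^2$, so $J(\mathcal C)$ has the form of the criterion of Viviano et al. (2023). Throughout, $C$ and $c_0$ denote positive universal constants that may change between statements, and $\|\cdot\|$ is the Euclidean or operator norm.

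## 3 Potential Outcomes, Estimand, and Risks

### 3.1 Two outcome classes

Potential outcomes are fixed functions $Y_i:\{-1,1\}^n\to[-1,1]$. The GATE and the distortion of unit $i$ are
$$\tau=\frac1n\sum_i\{Y_i(\mathbf 1)-Y_i(-\mathbf 1)\},\qquad e_i(z)=Y_i(z)-Y_i(z_i\mathbf 1).$$

In the *local class* $\mathcal Y_{\rm loc}$, $Y_i$ depends only on $z_i$ and on the $z_j$ with $P_{ij}>0$, and
$$|e_i(z)|\le\phi\sum_jP_{ij}\,\mathbb I\{z_j\ne z_i\}\qquad\text{for all }i,z.$$
When $P$ is a row-normalized adjacency matrix, this is the class of Viviano et al. (2023).

The *aggregate class* $\mathcal Y_{\rm agg}$ requires only
$$\frac1n\sum_i|e_i(z)|\le\phi\,b(z)\qquad\text{for all }z. \tag{3}$$
Cut edges thus limit the total distortion, but any unit may absorb it. This class contains the local class of $P$, and of every exposure matrix whose cuts are no larger than those of $P$. When $P$ is doubly stochastic, one example is the $t$-step exposure matrix $P^t/t$.

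### 3.2 Estimators and minimax risks

An estimator is a measurable function of $Z$ and the observed outcomes, possibly randomized. Under a common marginal $p$, the HT estimator is
$$\widehat\tau_{\rm HT}=\frac1n\sum_i\psi_iY_i(Z),\qquad \psi_i=\frac{\mathbb I\{Z_i=1\}-p}{v}.$$
The *risk* of a design and an estimator on a class is the supremum of $\mathbb E(\widehat\tau-\tau)^2$ over that class. We compare four infima of the risk.

| Risk | Designs | Estimators | Class |
|---|---|---|---|
| $R_{\rm cl}$ | cluster designs | HT | $\mathcal Y_{\rm agg}$ |
| $R_{\rm G}$ | sign-Gaussian designs | HT | $\mathcal Y_{\rm loc}$ |
| $R_{\rm HT}$ | all common-marginal laws, any $p$ | HT | $\mathcal Y_{\rm loc}$ |
| $R_{\rm all}$ | all laws | all | $\mathcal Y_{\rm agg}$ |

Cluster designs are evaluated on the larger class, so upper bounds on $R_{\rm cl}$ hold on both classes. By definition, $R_{\rm HT}\le R_{\rm G}\le R_{\rm cl}$ and $R_{\rm all}\le R_{\rm cl}$.

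**Proposition 3.1 (HT upper bounds).** *For a design with common marginal $1/2$, the HT risk on $\mathcal Y_{\rm agg}$ is at most*
$$8\|\Gamma\|/n+8\phi^2\,\mathbb E\,b(Z)^2.$$
*For the cluster design of $\mathcal C$, it is at most $8J(\mathcal C)$.*

**Meaning.** The criterion $J$ bounds the finite-sample risk of a partition without assumptions on degrees or cluster sizes. *Proof.* See Appendix A.1.

## 4 Lower Bounds over All Designs

### 4.1 The Horvitz–Thompson estimator

**Proposition 4.1 (Risk controls the disagreement metric).** *Let a common-marginal design have HT risk $r$ on $\mathcal Y_{\rm loc}$, and put $Q=n^{-2}\sum_{i,j}\Gamma_{ij}^2$. Then*
$$r\ge\max\{4Q,\ \phi^2b(d_Z)^2\}.$$
*Consequently $J(d_Z)\le 5r/4$ and $\kappa\le 5R_{\rm HT}/4$.*

**Meaning.** A precise design keeps exposure edges short and places almost all pairs of units far apart. The bias term is the expected-cut identity of Chen et al. (2026). Only linear outcomes are needed in the proof. *Proof.* See Appendix A.2.

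### 4.2 Arbitrary estimators

For a general estimator, the disagreement metric of the design need not be informative. We build a suitable metric from priors indexed by partitions. Let
$$\delta_{\mathcal C}(z)=\frac{1}{n^2V(\mathcal C)}\sum_{i\sim j}\mathbb I\{z_i\ne z_j\}$$
be the fraction of ordered within-cluster pairs, including diagonal pairs, that $z$ separates.

**Lemma 4.2 (Partition prior).** *If a design and an estimator have risk $r$ on $\mathcal Y_{\rm agg}$, then for every partition $\mathcal C$,*
$$8\pi^2r\ \ge\ \mathbb E\min\left\{V(\mathcal C),\ \frac{\phi^2b(Z)^2}{\delta_{\mathcal C}(Z)^2}\right\}. \tag{4}$$
*The ratio is read as $+\infty$ when $\delta_{\mathcal C}(Z)=0$.*

**Meaning.** To reach a risk well below $V(\mathcal C)$, an experiment must split the clusters of $\mathcal C$ while cutting few exposure edges. *Proof.* See Appendix A.3.

**Theorem 4.3 (Metric lower bound for all estimators).** *On every network, $\kappa\le1616\pi^2R_{\rm all}$.*

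**Meaning.** *Question:* can a nonlinear estimator or an irregular design escape the cut geometry? *Role:* on the aggregate class, neither can. Linear programming duality combines the splitting requirements of all partitions into one metric. *Boundary:* the constant is not optimized. *Proof.* See Appendix A.4.

**Corollary 4.4 (Reanalysis of a cluster experiment).** *Suppose $Z$ is constant on the clusters of $\mathcal C$, and any two distinct clusters disagree with probability at least $1/4$. Then every estimator has risk at least $J(\mathcal C)/(136\pi^2)$ on $\mathcal Y_{\rm agg}$.*

**Meaning.** For a fixed partition, neither a different estimator nor balanced complete randomization of the clusters improves the order of the risk on this class. *Proof.* See Appendix A.5.

## 5 The Price of Clustering

### 5.1 Universal upper bounds

**Theorem 5.1 (Clusters against all designs).** *For every $n$, $P$ and $\phi$, and for both $R=R_{\rm HT}$ and $R=R_{\rm all}$,*
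$$R\ \le\ R_{\rm cl}\ \le\ C\,R\,\ell(R)^2.$$
*Any partition minimizing $J$ attains the upper bound.*

**Meaning.** *Question:* how much is lost by insisting on a fixed partition and independent coins? *Role:* the loss is at most the squared logarithm of the effective sample size $1/R$. In particular, along any sequence of networks, cluster designs are consistent whenever either benchmark is. *Boundary:* the classes contain no covariate information that a design could balance. *Proof.* See Appendix B.2.

**Theorem 5.2 (Clusters against Gaussian designs).** *For every $n$, $P$ and $\phi$,*
$$R_{\rm G}\ \le\ R_{\rm cl}\ \le\ C\,R_{\rm G}\,\ell(R_{\rm G}).$$

**Meaning.** The disagreement metric of a sign-Gaussian design is Euclidean up to a constant factor, and this makes it cheaper to round. The bound covers every latent covariance, including low-rank and Kronecker ones. *Proof.* See Appendix B.3.

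### 5.2 Sharpness

The first example uses a vector-valued version of the edge-isoperimetric inequality on the cube (Harper, 1964). Let $x^a$ denote $x$ with coordinate $a$ flipped.

**Lemma 5.3 (Angular isoperimetry).** *Attach a unit vector $u_x$ to each $x\in\{-1,1\}^k$, and let $\theta(x,y)$ be the angle between $u_x$ and $u_y$. For independent uniform $x$ and $y$,*
$$\sum_{a=1}^k\mathbb E\,\theta(x,x^a)\ \ge\ \log\frac1{\mathbb E\langle u_x,u_y\rangle^2}.$$

**Meaning.** On the cube, making most pairs of vectors nearly orthogonal forces logarithmic total rotation along the edges. *Proof.* See Appendix C.1.

**Theorem 5.4 (The logarithms are necessary).** *Take $\phi=1$ and let $k\to\infty$.*

*(i) On the hypercube $\{-1,1\}^k$, with $P_{xy}=1/k$ for neighbors,*
$$R_{\rm HT}\asymp R_{\rm all}\asymp\frac1{k^2},\qquad R_{\rm G}\asymp R_{\rm cl}\asymp\frac{\log^2k}{k^2}.$$
*The lower bound of order $k^{-2}\log^2k$ also holds for random partitions with independent fair coins and HT on $\mathcal Y_{\rm loc}$. It holds as well for every design and estimator covered by Corollary 4.4.*

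*(ii) There are finite networks with symmetric stochastic $P$ on which*
$$R_{\rm G}\asymp\frac1k,\qquad R_{\rm cl}\asymp\frac{\log k}{k}.$$

**Meaning.** *Question:* can a correlated design beat every partition by an unbounded factor? *Role:* it can, and the exponents in Theorems 5.1 and 5.2 are exact. In (i), a rate-optimal design assigns treatment by the parity of two random coordinates, and no sign-Gaussian design improves the order of the cluster risk. *Boundary:* sharpness is in terms of the risk. In terms of $n$ alone, our results place the largest ratio between orders $(\log\log n)^2$ and $\log^2n$. *Proof.* See Appendices C.2–C.3.

### 5.3 Computation

**Theorem 5.5 (Choosing the clusters).** *Let $R=\min\{R_{\rm HT},R_{\rm all}\}$. Given $P$ and $\phi$, a randomized polynomial-time algorithm returns, with probability at least $1-1/n$, a partition whose HT risk on $\mathcal Y_{\rm agg}$ is at most*
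$$C\,R\,\ell(R)\log n.$$
*If the undirected support graph of $P$ excludes the complete graph $K_h$ as a minor, the bound improves to $C_hR$, where $C_h$ depends only on $h$.*

**Meaning.** The algorithm solves one semidefinite relaxation of (2) and rounds it. Its guarantee is relative to all designs, so it also approximates the best partition. On planar networks and trees, cluster randomization is minimax up to a constant. *Proof.* See Appendix B.4.

**Remark 5.6 (Why there are two benchmarks).** Theorem 5.1 cannot be extended to arbitrary estimators on the local class. There, an estimator can discard distorted units because it knows which units they are. On the hypercube, the conflict graph design of Kandiros et al. (2024) attains risk $O(k^2/2^k)$ on $\mathcal Y_{\rm loc}$ in this way. The aggregate class removes that knowledge.

## 6 Conclusion

For both benchmarks, the restriction to cluster designs costs at most a squared logarithm of the effective sample size, and some networks make it cost that much. Gaussian thresholding can recover one of the two logarithms, but it may recover neither. Within these models, a gain of larger order over a given clustering means that the clustering was poorly chosen. The exact dependence of the ratio on $n$ remains open.

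## A Proofs of the Risk Bounds

### A.1 Proof of Proposition 3.1

Put $y_i=Y_i(\mathbf 1)+Y_i(-\mathbf 1)\in[-2,2]$. At $p=1/2$ we have $\psi_i=2Z_i$, and
$$2Z_iY_i(Z_i\mathbf 1)=Z_iy_i+Y_i(\mathbf 1)-Y_i(-\mathbf 1).$$
Hence
$$\widehat\tau_{\rm HT}-\tau=\frac1n\langle Z,y\rangle+\frac2n\sum_iZ_ie_i(Z).$$
By (3), the last term is at most $2\phi b(Z)$ in absolute value. Therefore
$$\mathbb E(\widehat\tau_{\rm HT}-\tau)^2\le \frac{2}{n^2}y^\top\Gamma y+8\phi^2\,\mathbb E\,b(Z)^2.$$
The first claim follows from $\|y\|^2\le4n$. For a cluster design, $y^\top\Gamma y=\sum_c(\sum_{i\in c}y_i)^2\le4n^2V(\mathcal C)$ and $b(Z)\le b(\mathcal C)$. ∎

### A.2 Proof of Proposition 4.1

First take constant outcomes $Y_i\equiv y_i$ with $y\in\{-1,1\}^n$. Then $\tau=0$, and the mean squared error is $y^\top\Gamma y/(vn^2)$. Average this over $y$ drawn from the law of $Z$. Since $\mathbb E\,y_iy_j=4v\Gamma_{ij}+(2p-1)^2$ and $\Gamma\succeq0$, the average is at least $4Q$.

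Next take
$$Y_i(z)=\phi z_i\sum_jP_{ij}\,\mathbb I\{z_j\ne z_i\}=\frac\phi2\sum_jP_{ij}(z_i-z_j).$$
These outcomes belong to $\mathcal Y_{\rm loc}$ and have $\tau=0$. Common marginals make the two orientations of a disagreement equally likely, so
$$\mathbb E\,\psi_iZ_i\,\mathbb I\{Z_j\ne Z_i\}=\frac{\Pr(Z_i\ne Z_j)}2\left(\frac1p+\frac1{1-p}\right)=d_Z(i,j).$$
The bias is therefore $\phi b(d_Z)$. Finally, $V(d_Z)=n^{-2}\sum_{i,j}(\Gamma_{ij})_+^2\le Q$, which gives $J(d_Z)\le r+r/4$. ∎

### A.3 Proof of Lemma 4.2

*The prior.* Write $V=V(\mathcal C)$. Let $f(x)=2\cos^2(\pi x)$ on $[-1/2,1/2]$, and $f=0$ elsewhere. This density is continuously differentiable and has Fisher information $4\pi^2$. Draw $U$ and all $\beta_c^+,\beta_c^-$, $c\in\mathcal C$, independently from $f$.

For an assignment $z$, let $s_c=s_c(z)$ be the less frequent sign in cluster $c$, with ties broken by a fixed rule. Let $m_c$ be the number of units of $c$ with that sign, divided by $n$. If $z$ is constant on $c$, then $s_c$ is the absent sign and $m_c=0$. Put
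$$a(z)=\min\left\{V^{-1/2},\ \frac{\phi b(z)}{V\delta_{\mathcal C}(z)}\right\},$$
and for $i\in c$ define
$$Y_i(z)=\beta_c^{z_i}-U\,a(z)\,\mu_cs_c\,\mathbb I\{z_i=s_c\}.$$

Since $\mu_c\le\sqrt V$, these outcomes lie in $[-1,1]$. The second term vanishes at $z=\pm\mathbf 1$, so it equals $e_i(z)$ and $\tau=\sum_c\mu_c(\beta_c^+-\beta_c^-)$. Because $m_c\le\mu_c/2$,
$$\frac1n\sum_i|e_i(z)|\le a(z)\sum_cm_c\mu_c\le 2a(z)\sum_cm_c(\mu_c-m_c)=a(z)V\delta_{\mathcal C}(z)\le\phi b(z).$$
The prior is thus supported on $\mathcal Y_{\rm agg}$.

*The Bayes risk.* We use the argument behind the van Trees inequality (Gill and Levit, 1995). Condition on $Z=z$ and on any auxiliary randomness, both of which are independent of the prior. Write $a=a(z)$. Clipping the estimator to $[-2,2]$ cannot increase its error, so assume it is bounded.

The observations are functions of $W=(W_c,W_c')_c$, where
$$W_c=\beta_c^{-s_c},\qquad W_c'=\beta_c^{s_c}-Ua\mu_cs_c.$$
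In these coordinates,
$$\tau=\sum_c\mu_cs_c(W_c'-W_c)+aVU,$$
and the joint density of $(U,W)$ is
$$F(u,w)=f(u)\prod_cf(w_c)\,f(w_c'+ua\mu_cs_c).$$
The score $S=\partial_u\log F$ is a sum of independent centered terms, so
$$\mathbb ES^2=4\pi^2(1+a^2V)\le8\pi^2.$$
Integration by parts in $u$, with $w$ fixed, gives $\mathbb E[(\widehat\tau-\tau)S]=aV$. By Cauchy–Schwarz,
$$\mathbb E[(\widehat\tau-\tau)^2\mid Z=z]\ge\frac{a^2V^2}{8\pi^2}.$$
The quantity $a^2V^2$ is the minimum in (4). Averaging over $Z$ completes the proof. ∎

### A.4 Proof of Theorem 4.3

Put $s=16\pi^2R_{\rm all}$. Lemma 4.2 for the singleton partition gives $s\ge2/n>0$. Let $\mathcal P$ be the set of partitions with $V(\mathcal C)\ge s$.

*Step 1: one cut for each mixture of partitions.* Let $\nu$ be a distribution on $\mathcal P$. Average (4) over $\nu$, bound the expectation over $Z$ below by the minimum over assignments, and take the infimum over designs and estimators. This yields an assignment $z$ with
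$$\mathbb E_\nu\min\left\{V(\mathcal C),\frac{\phi^2b(z)^2}{\delta_{\mathcal C}(z)^2}\right\}\le\frac s2.$$
By Markov's inequality, the minimum is below $s$ with $\nu$-probability at least $1/2$. On that event $\delta_{\mathcal C}(z)>\phi b(z)/\sqrt s$, since $V(\mathcal C)\ge s$. Hence
$$\mathbb E_\nu\delta_{\mathcal C}(z)>0,\qquad \phi b(z)\le2\sqrt s\;\mathbb E_\nu\delta_{\mathcal C}(z). \tag{5}$$

*Step 2: duality.* Consider the finite linear program
$$\min_{\lambda\ge0}\ \sum_z\lambda_z\,\phi b(z)\quad\text{subject to}\quad\sum_z\lambda_z\,\delta_{\mathcal C}(z)\ge1\quad(\mathcal C\in\mathcal P).$$
Its dual maximizes $\sum_{\mathcal C}\alpha_{\mathcal C}$ over $\alpha\ge0$, subject to $\sum_{\mathcal C}\alpha_{\mathcal C}\delta_{\mathcal C}(z)\le\phi b(z)$ for every $z$. The dual is feasible at zero. Applying (5) to the normalization of any nonzero feasible $\alpha$ shows that its value is at most $2\sqrt s$.

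Strong duality therefore gives a feasible $\lambda$ for which $d=\sum_z\lambda_zd^z$ satisfies $\phi b(d)\le2\sqrt s$. If $\mathcal P$ is empty, take $\lambda=0$. The constraint for $\mathcal C$ says that the average $d$-distance over within-cluster pairs is at least one. Consequently,
$$\text{every partition whose clusters have }d\text{-diameter below }1\text{ has }V(\mathcal C)<s. \tag{6}$$

*Step 3: few pairs are close.* Let $B_i=\{j:d_{ij}\le1/5\}$. Scan the units in decreasing order of $|B_i|$, and call $i$ a center if $B_i$ is disjoint from the balls of all earlier centers. Every unit $i$ then has a center $x(i)$ with $B_i\cap B_{x(i)}\ne\varnothing$ and $|B_i|\le|B_{x(i)}|$.

The sets $A_x=\{i:x(i)=x\}$ form a partition with diameters at most $4/5$. The balls of the centers, completed by singletons, form a partition with diameters at most $2/5$. By Cauchy–Schwarz and (6),
$$\sum_i|B_i|\le\sum_x|A_x||B_x|\le\Big(\sum_x|A_x|^2\Big)^{1/2}\Big(\sum_x|B_x|^2\Big)^{1/2}<n^2s.$$
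Thus $V(5d)\le s$, and $\kappa\le J(5d)\le100s+s=1616\pi^2R_{\rm all}$. ∎

### A.5 Proof of Corollary 4.4

Let $r$ be the risk. Since $\delta_{\mathcal C}(Z)=0$ almost surely, Lemma 4.2 gives $V(\mathcal C)\le8\pi^2r$.

Apply the lemma again with the one-cluster partition, for which $V=1$ and $\delta\le1$. As $\phi b(Z)\le1$, this gives $\phi^2\,\mathbb E\,b(Z)^2\le8\pi^2r$. The disagreement assumption gives $\mathbb E\,b(Z)\ge b(\mathcal C)/4$, so $\phi^2b(\mathcal C)^2\le128\pi^2r$. Adding the two bounds proves the claim. ∎

## B Proofs for the Rounding Results

### B.1 Rounding lemmas

The functions $x\ell(x)$ and $x\ell(x)^2$ are increasing, because $x\ell'(x)=-1/(1+ex)$ and $\ell(x)\ge1+1/(1+ex)$. Since $\ell$ is decreasing, for $K\ge1$ and $j\in\{1,2\}$,
$$0<x\le KR\quad\Longrightarrow\quad x\,\ell(x)^j\le KR\,\ell(R)^j. \tag{7}$$
We also use $e^{-\ell(x)}\le x$.

For $A\ge1$, call a random partition an *$A$-rounding* of a metric $d$ if:

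- $\Pr(i\not\sim j)\le Ad_{ij}$ whenever $P_{ij}>0$;
- $\Pr(i\sim j)\le J(d)$ whenever $d_{ij}\ge1/2$.

**Lemma B.1.** *With probability at least $1/3$, an $A$-rounding satisfies $J(\mathcal C)\le15A^2J(d)$.*

*Proof.* We have $\mathbb E\,b(\mathcal C)\le Ab(d)$. Pairs with $d_{ij}<1/2$ make up a fraction at most $4V(d)$ of all pairs, so $\mathbb E\,V(\mathcal C)\le4V(d)+J(d)$. By Markov's inequality, with probability at least $1/3$ neither variable exceeds three times its bound. On that event,
$$J(\mathcal C)\le9A^2\phi^2b(d)^2+12V(d)+3J(d)\le15A^2J(d).\qquad∎$$

**Lemma B.2 (Euclidean rounding).** *Let $L\ge1$. Suppose vectors $f_i$ satisfy $\|f_i-f_j\|\le Ld_{ij}$ for all pairs, and $\|f_i-f_j\|\ge1/2$ whenever $d_{ij}\ge1/2$. Then $d$ has an $A$-rounding with $A=L\sqrt{32\,\ell(J(d))}$, which can be sampled in expected polynomial time.*

*Proof.* Put $\sigma=\sqrt{32\,\ell(J(d))}$, and let $q_i$ be the density of $N(\sigma f_i,I)$. In each round, independently draw $\xi$ from $n^{-1}\sum_jq_j$ and $U$ uniformly from $[0,1]$. Unit $i$ *fires* if $U\le q_i(\xi)/\sum_jq_j(\xi)$. Group the units by the first round in which they fire. Each unit fires with probability $1/n$ per round, so the expected number of rounds is $O(n\log n)$.

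Fix $i,j$ and put $x=\sigma\|f_i-f_j\|$. The total variation distance between $q_i$ and $q_j$ is $T=2\Phi(x/2)-1$, where $\Phi$ is the standard normal distribution function. In one round, both units fire with probability $(1-T)/n$, and at least one fires with probability $(1+T)/n$. Thus $\Pr(i\sim j)=(1-T)/(1+T)$, and
$$\Pr(i\not\sim j)\le2T\le x\le Ad_{ij},\qquad \Pr(i\sim j)\le2\Phi(-x/2)\le e^{-x^2/8}.$$
If $d_{ij}\ge1/2$, the last bound is at most $e^{-\sigma^2/32}\le J(d)$. ∎

### B.2 Proof of Theorem 5.1

Let $d=\sum_z\lambda_zd^z\in\mathcal K$ and $t>0$. Retain each assignment $z$ independently with probability $1-e^{-t\lambda_z}$. Put two units in the same cluster if they agree in every retained assignment. Then
$$\Pr(i\sim j)=e^{-td_{ij}}. \tag{8}$$
For $t=2\ell(J(d))$, this is a $t$-rounding. Lemma B.1 gives
$$\min_{\mathcal C}J(\mathcal C)\le60\,J(d)\,\ell(J(d))^2.$$
Let $J(d)$ decrease to $\kappa$. By Proposition 3.1, a partition minimizing $J$ has risk at most $480\,\kappa\,\ell(\kappa)^2$. Proposition 4.1, Theorem 4.3 and (7) finish the proof. ∎

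### B.3 Proof of Theorem 5.2

Consider a sign-Gaussian design with HT risk $r$ on $\mathcal Y_{\rm loc}$. Let $\theta_{ij}$ be the angle between $u_i$ and $u_j$. Since $\Pr(Z_i\ne Z_j)=\theta_{ij}/\pi$, equation (1) gives $d_Z(i,j)=2\theta_{ij}/\pi$. Hence
$$d_Z(i,j)\le\|u_i-u_j\|=2\sin(\theta_{ij}/2)\le\frac\pi2\,d_Z(i,j).$$
Lemma B.2 applies with $f_i=u_i$ and $L=\pi/2$. Lemma B.1 and Proposition 3.1 then give $R_{\rm cl}\le C\,J(d_Z)\,\ell(J(d_Z))$. By Proposition 4.1 and (7), this is at most $Cr\,\ell(r)$. Take the infimum over designs. ∎

### B.4 Proof of Theorem 5.5

*Relaxation.* A metric has *negative type* if it can be written as $d_{ij}=\|w_i-w_j\|^2$. Minimizing the convex function $J$ over negative-type metrics bounded by $2$ is a semidefinite program of polynomial size.

Its value is at most $4\kappa$. To see this, take $d\in\mathcal K$ and set $\tilde d_{ij}=2(1-e^{-d_{ij}})$. By (8), $\tilde d$ is a nonnegative combination of partition metrics, so it is a negative-type metric. Also $\min(d,1)\le\tilde d\le2d$, which gives $J(\tilde d)\le4J(d)$. Solving the program to additive accuracy $1/n\le\kappa$ produces a negative-type metric $d$ with $J(d)\le5\kappa\le CR$.

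*General networks.* We use Theorem 3.1 of Arora, Lee and Naor (2008) at a fixed scale. There are universal constants $C_1\ge2$ and $p_1>0$ such that every $n$-point negative-type metric admits a random subset $S$ with
$$\Pr\left\{j\in S\ \text{ and }\ d(i,S)\ge\frac1{C_1\sqrt{\log n}}\right\}\ge p_1\qquad\text{whenever }d_{ij}\ge\tfrac12.$$
The subset can be sampled in polynomial time (Chawla et al., 2008; Chlamtac et al., 2006).

Draw $M=O(\log n)$ independent copies $S_1,\dots,S_M$. By a Chernoff bound and a union bound, with probability at least $1/2$ the displayed event occurs at least $p_1M/2$ times for every such pair. Put
$$f_i=\frac L{\sqrt M}\big(\min\{d(i,S_m),1\}\big)_{m\le M},\qquad L=C_1\sqrt{\frac{\log n}{2p_1}}.$$
These vectors then satisfy the hypotheses of Lemma B.2. By Lemma B.1 and (7), one trial returns, with constant probability, a partition with $J(\mathcal C)\le CR\,\ell(R)\log n$. Run $O(\log n)$ trials, each with a polynomial time limit, and keep the partition with the smallest $J$. Proposition 3.1 gives the risk bound.

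*Excluded minors.* We use the decomposition theorem of Klein, Plotkin and Rao (1993) in its standard randomized form. Given a $K_h$-minor-free graph with nonnegative edge lengths and $\Delta>0$, one can sample in polynomial time a partition with two properties. Units in the same cluster are within shortest-path distance $\Delta$, and each edge is cut with probability at most $A_h/\Delta$ times its length. Here $A_h\ge1$ depends only on $h$.

Apply this to the support graph with lengths $d_{ij}$ and $\Delta=1/4$. Shortest-path distance dominates $d$, so no pair with $d_{ij}\ge1/2$ shares a cluster. The result is a $4A_h$-rounding. Lemma B.1, repetition and Proposition 3.1 complete the proof. ∎

## C Proofs for the Sharpness Results

### C.1 Proof of Lemma 5.3

We telescope an entropy over the coordinates, as in Nayak (1999). For a positive semidefinite matrix $\rho$ of trace one, let $H(\rho)=-\operatorname{tr}\rho\log\rho$. Define
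$$\chi(\rho,\rho')=H\Big(\frac{\rho+\rho'}2\Big)-\frac{H(\rho)+H(\rho')}2.$$
This is the average of the matrix relative entropies of $\rho$ and $\rho'$ with respect to their midpoint. Relative entropy is jointly convex (Lindblad, 1974), so $\chi$ is jointly convex.

For unit vectors $u,u'$ at angle $\theta$, the midpoint of $uu^\top$ and $u'u'^\top$ has eigenvalues $t$ and $1-t$, apart from zeros, where $t=(1-|\cos\theta|)/2$. Applying $\log(1/t)\le(1-t)/\sqrt t$ to $t$ and to $1-t$ gives
$$\chi(uu^\top,u'u'^\top)=t\log\frac1t+(1-t)\log\frac1{1-t}\le2\sqrt{t(1-t)}=\sin\theta\le\theta.$$

Let $\rho_a(x_1,\dots,x_a)=\mathbb E[u_xu_x^\top\mid x_1,\dots,x_a]$. By joint convexity over the coordinates after $a$,
$$\mathbb EH(\rho_{a-1})-\mathbb EH(\rho_a)=\mathbb E\,\chi\big(\rho_a(x_{<a},1),\rho_a(x_{<a},-1)\big)\le\mathbb E\,\theta(x,x^a).$$
Sum over $a$, and note that $H(\rho_k)=0$ because $\rho_k$ has rank one. Finally, Jensen's inequality gives $H(\rho_0)\ge-\log\operatorname{tr}\rho_0^2$, and $\operatorname{tr}\rho_0^2=\mathbb E\langle u_x,u_y\rangle^2$. ∎

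### C.2 Proof of Theorem 5.4(i)

*A good design.* Choose a uniform pair of distinct coordinates $\{a,a'\}$ and an independent fair sign $\zeta$. Set $Z_x=\zeta x_ax_{a'}$. The marginals are $1/2$, and $b(Z)=2/k$ always. The functions $x\mapsto x_ax_{a'}$ are orthogonal, so $\|\Gamma\|/n=1/\binom k2\le4/k^2$. Proposition 3.1 gives
$$\max\{R_{\rm HT},R_{\rm all}\}\le64/k^2.$$
By Theorem 5.1 and (7), $R_{\rm G}\le R_{\rm cl}\le Ck^{-2}\log^2k$.

*Gaussian designs.* For a sign-Gaussian design, $\langle u_x,u_y\rangle=\sin(\pi\Gamma_{xy}/2)$, so $\mathbb E\langle u_x,u_y\rangle^2\le\pi^2Q/4$. Since $d_Z=2\theta/\pi$, Lemma 5.3 gives
$$b(d_Z)\ge\frac2{\pi k}\log\frac4{\pi^2Q}.$$
Either $Q\ge1/k$, or $b(d_Z)\ge c_0k^{-1}\log k$ for large $k$. In both cases, Proposition 4.1 bounds the risk below by $c_0k^{-2}\log^2k$. This determines the orders of $R_{\rm G}$ and $R_{\rm cl}$.

Now write either benchmark as $R=\varepsilon k^{-2}$, and suppose $\varepsilon\le1$. Theorem 5.1 implies
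$$\varepsilon\{2\log k+\log(1/\varepsilon)+2\}^2\ge c_0\log^2k.$$
Hence $\varepsilon$ is bounded away from zero, and $R\asymp k^{-2}$.

*Other cluster experiments.* Apply Lemma 5.3 with one orthonormal basis vector per cluster. This gives
$$b(\mathcal C)\ge\frac2{\pi k}\log\frac1{V(\mathcal C)}.$$
Splitting into cases according to whether $V(\mathcal C)\ge1/k$ shows that $J(\mathcal C)\ge c_0k^{-2}\log^2k$. Corollary 4.4 transfers this bound to every estimator.

For a random partition with independent fair coins, the outcomes $Y_i\equiv1$ have mean squared error $4\,\mathbb EV(\mathcal C)$. By Jensen's inequality,
$$b(d_Z)=\mathbb E\,b(\mathcal C)\ge\frac2{\pi k}\log\frac1{\mathbb EV(\mathcal C)}.$$
The same case split and Proposition 4.1 give the stated bound. ∎

### C.3 Proof of Theorem 5.4(ii)

*The network.* Let $\alpha=k^{-1/2}$. Let $X,X'$ be jointly Gaussian standard vectors in $\mathbb R^k$ with cross-covariance $(\cos\alpha)I$. Divide the real line into an even number $N$ of intervals of equal standard normal measure. The units are the $n=N^k$ product cells $D_i$, and
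$$P_{ij}=n\Pr(X\in D_i,\ X'\in D_j).$$
This matrix is symmetric and stochastic. We choose $N$ below.

*A good Gaussian design.* Let $m_i$ be the vector of medians of the intervals defining $D_i$, and put $u_i=m_i/\|m_i\|$. Symmetry under coordinate permutations and sign changes gives $n^{-1}\sum_iu_iu_i^\top=I/k$. The Gram matrix $\Omega$ of the $u_i$ therefore has $\|\Omega\|/n=1/k$.

The matrix $\Gamma=(2/\pi)\arcsin[\Omega]$, with the function applied entrywise, is a convex combination of odd entrywise powers of $\Omega$. For any correlation matrix $B$, the Schur product theorem gives $(\|\Omega\|I-\Omega)\circ B\succeq0$, so $\|\Omega\circ B\|\le\|\Omega\|$. It follows that $\|\Gamma\|/n\le1/k$.

Fix $k$ and let $N\to\infty$. The median vectors of the cells containing $X$ and $X'$ converge almost surely to $X$ and $X'$. Thus, for every fixed $g\ne0$,
$$b(Z)\longrightarrow\Pr\{\langle g,X\rangle\langle g,X'\rangle<0\}=\alpha/\pi.$$
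By bounded convergence, we can fix $N$ so that $\mathbb E\,b(Z)^2\le1/k$. Proposition 3.1 then gives $R_{\rm G}\le16/k$.

*All partitions.* Borell's (1985) theorem states that, among sets $S$ of a given Gaussian measure, half-spaces maximize $\Pr(X\in S,X'\in S)$. Suppose $S$ has measure $\Phi(-t)$ with $t\ge1$. The standard formula for bivariate normal orthant probabilities gives
$$\Pr(X\in S,X'\notin S)\ge\frac1{2\pi}\int_0^\alpha\exp\Big\{-\frac{t^2}{1+\cos w}\Big\}\,dw.$$
For $0\le w\le\min(\alpha,1/t)$,
$$\frac{t^2}{1+\cos w}=\frac{t^2}2\{1+\tan^2(w/2)\}\le\frac{t^2+1}2.$$
Combining this with $\Phi(-t)\le e^{-t^2/2}/(t\sqrt{2\pi})$ yields
$$\Pr(X\in S,X'\notin S)\ge\frac15\min(\alpha t,1)\,\Pr(X\in S). \tag{9}$$

Suppose $V(\mathcal C)\le k^{-1/2}$. By Markov's inequality, clusters with $\mu_c\le2k^{-1/2}$ contain at least half of the units. For large $k$, the union of the cells in any such cluster has measure $\Phi(-t)$ with $t\ge\frac12\sqrt{\log k}\ge1$. Summing (9) over these clusters gives
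$$b(\mathcal C)\ge\frac1{20}\sqrt{\frac{\log k}k}.$$
If instead $V(\mathcal C)>k^{-1/2}$, then $J(\mathcal C)>k^{-1/2}$. Hence every partition has $J(\mathcal C)\ge c_0k^{-1}\log k$, and Proposition 4.1 gives $R_{\rm cl}\ge c_0k^{-1}\log k$.

Theorem 5.2 and (7) give the matching bound $R_{\rm cl}\le Ck^{-1}\log k$. Finally, if $R_{\rm G}=\varepsilon/k$ with $\varepsilon\le1$, Theorem 5.2 implies
$$\varepsilon\{\log k+\log(1/\varepsilon)+2\}\ge c_0\log k.$$
So $\varepsilon$ is bounded away from zero, and $R_{\rm G}\asymp1/k$. ∎
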